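\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amssymb, times, hyperref}

\DeclareMathOperator{\Symp}{Symp}
\newcommand{\Proj}{\mathbb{CP}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bigO}{\mathcal{O}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}

\title{Arbitrarily long factorizations of fibered Dehn twists}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all large $d$, the fibered Dehn twist of the affine Fermat surface of degree $d$ is a product of $m$ positive Dehn twists along Lagrangian spheres for every even $m \geq d(d-1)^{3}$. Consequently there are Brieskorn contact $5$-manifolds whose Weinstein fillings have unbounded third Betti number. The factorizations are built from commutator relations on del Pezzo surfaces with a curve removed.
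\end{abstract}
\maketitle

\numberwithin{equation}{subsection}

\section{Introduction}

This article concerns the possible lengths of factorizations of a single symplectic mapping class into positive Dehn twists, on a Weinstein $4$-manifold $F$. Oba \cite{Oba:Relation} found a fibered Dehn twist $\tau_{\partial F}$ with factorizations of lengths $4$ and $6$. Avdek \cite{Avdek} placed this example in the framework of pencil pairs. He used Fano $3$-folds to find an affine $K3$ surface whose fibered Dehn twist has factorizations of five different lengths.

Algebraic pencils can supply only finitely many lengths for a given $F$, because smooth projective $3$-folds of a given degree have finitely many Euler characteristics. We show that infinitely many lengths occur nonetheless, and that for long factorizations parity can be the only constraint.

\begin{thm}\label{Thm:Main}
Let $F_{d} = \{x^{d} + y^{d} + z^{d} = 1\} \subset \C^{3}$. There is a $d_{0}$ such that for all $d \geq d_{0}$, the fibered Dehn twist $\tau_{\partial F_{d}} \in \pi_{0}\Symp^{c}(F_{d})$ is a product of $m$ positive Dehn twists along Lagrangian spheres for
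\begin{equation*}
\text{every even } m \geq d(d-1)^{3},
\end{equation*}
and for no odd $m$.
\end{thm}

The length $d(d-1)^{3}$ comes from a pencil on a degree $d$ hypersurface in $\Proj^{4}$, and the exclusion of odd lengths is from \cite[\S 2.2]{Avdek}. We have not tried to optimize $d_{0}$. The next example is small and fully explicit.

\begin{thm}\label{Thm:Explicit}
Let $S \subset \Proj^{7}$ be the del Pezzo surface of degree $7$, let $B \subset S$ be a transverse intersection with a cubic hypersurface, and let $F$ be the associated cyclic triple cover of $S \setminus B$. Then $\tau_{\partial F}$ is a product of $420 + 224j$ positive Dehn twists for every $j \geq 0$.
\end{thm}

\begin{cor}\label{Cor:Fillings}
Let $j \geq 0$.
\begin{enumerate}
\item For $d \geq d_{0}$, the contact link of $x^{d} + y^{d} + z^{d} + w^{d} = 0$ has a Weinstein filling homotopy equivalent to a wedge of $(d-1)^{4} + 2j$ three-spheres.
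\item There is a closed, simply connected symplectic $6$-manifold $X_{j}$ with $c_{1} = 0$, $\int \omega^{3} = 21$, $b_{2} \leq 97$ and $\chi = -180 - 224j$. The class $[\omega]$ is Poincar\'{e} dual to a symplectic divisor which, with its normal bundle, is independent of $j$.
\end{enumerate}
\end{cor}

To our knowledge these are the first arbitrarily long positive factorizations on Weinstein manifolds of dimension greater than $2$. They also appear to give the first contact manifolds of dimension greater than $3$ whose Weinstein fillings have unbounded Euler characteristic. Earlier results are reviewed in \S \ref{Sec:Known}. We do not settle the case $\dim F > 4$, or the case of the $K3$ surface in \cite{Avdek}.

The proof has three parts. In \S \ref{Sec:Commutators} we show that a positive word which is a product of a bounded number of commutators can be inserted into a factorization of a fibered Dehn twist of higher degree. In \S \ref{Sec:Embedding} we embed any Weinstein $4$-dimensional domain with $c_{1} = 0$ into a Fermat surface. In \S \ref{Sec:DelPezzo} we find the required commutators.

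\subsection{Conventions}

Varieties are complex, and $\dim$ means real dimension. A smooth affine variety in $\C^{N}$ carries the restriction of the standard Liouville form $\beta$, which makes it a complete Weinstein manifold of finite type. Products of mapping classes are compositions, loops are multiplied in the corresponding order, and $[f,g] = fgf^{-1}g^{-1}$.

\section{Background}

\subsection{Positive factorizations}

For a symplectic $4$-manifold $F$ write $G(F) = \pi_{0}\Symp^{c}(F)$. An element is \emph{positive of length $m$} if it is a product of $m$ positive Dehn twists $\tau_{L}$ along Lagrangian spheres. Since $\phi\tau_{L}\phi^{-1} = \tau_{\phi L}$, this property is preserved by conjugation by any $\phi \in G(F)$.

Each $\tau_{L}$ acts on $H_{2}(F;\mathbb{Q})$ as a reflection, while a fibered Dehn twist acts as the identity. Taking determinants gives the following.

\begin{lemma}[{\cite[\S 2.2]{Avdek}}]\label{Lemma:Parity}
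Every positive factorization of a fibered Dehn twist on a Weinstein $4$-manifold has even length.
\end{lemma}

\subsection{Known results on lengths and fillings}\label{Sec:Known}

For $\dim F = 2$, arbitrarily long factorizations were discovered by Baykur and Van Horn-Morris \cite{BV1, BV2}, starting from commutator relations of Baykur, Korkmaz and Monden \cite{BKM}. See also \cite{DKP, BMV}. The strategy of looking for long positive words of bounded commutator length comes from these papers.

For $\dim F \geq 4$, powers of the relations in \cite{Oba:Relation, Avdek} exhibit any finite number of lengths. By \cite[\S 2.3]{Avdek}, any even number is a difference of two lengths on some $F$ depending on that number. On the contact side, Lazarev \cite{Lazarev} constructs contact manifolds with any finite number of fillings of prescribed topology. Oba \cite{Oba:Fillings} and Zhou \cite{Zhou} construct infinite families of fillings, distinguished by invariants other than the Euler characteristic.

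\subsection{Review of algebraic monodromy}\label{Sec:Monodromy}

The material of this subsection is standard; compare \cite{Seidel:Graded, Seidel:LES, Keating:Free, AA}.

Let $B$ be a smooth curve in the hyperplane at infinity of $\C^{N} \subset \Proj^{N}$. A \emph{$B$-surface} is an affine surface $F \subset \C^{N}$ whose closure is smooth and meets that hyperplane transversely along $B$. A \emph{family} of $B$-surfaces over a connected manifold $P$ is one whose closures form a smooth fiber bundle inside $P \times \Proj^{N}$.

Let $Y$ be the intersection of the affine cone over $B$ with the unit sphere. By transversality, the rescaled links $R^{-1}(F \cap \{|x| = R\})$ converge smoothly to $Y$ as $R \to \infty$, locally uniformly in families. Gray's theorem therefore identifies the end of each $B$-surface with the end of the symplectization of $Y$, up to a contractible choice. Moser's argument \cite[\S 11.2]{CE} assigns to a path in $P$ a path of exact symplectomorphisms respecting these identifications. This defines the monodromy homomorphism $\pi_{1}(P) \to G(F)$.

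The fibered Dehn twist $\tau_{\partial F}$ is supported in the end. There it rotates $Y$ by an angle which decreases from $2\pi$ to $0$. We use three properties of monodromy.

\begin{enumerate}
\item[(M1)] \emph{Picard--Lefschetz.} Suppose the surfaces are the level sets of a holomorphic function on a smooth $3$-fold, and one level has a single critical point, which is non-degenerate. Then the monodromy counterclockwise around that level is a positive Dehn twist.
\item[(M2)] \emph{Rotation.} The loop $e^{i\theta}F$, $\theta \in [0, 2\pi]$, has monodromy $\tau_{\partial F}$.
\item[(M3)] \emph{Tracking.} Let $F_{\theta}$, $\theta \in [0,2\pi]$, be a loop, and let $\iota_{\theta}: K \to F_{\theta}$ be a path of embeddings of a compact $4$-manifold with boundary. If each $\iota_{\theta}^{\ast}\beta - \iota_{0}^{\ast}\beta$ is exact, then the monodromy has a representative $\sigma$ with $\sigma\iota_{0} = \iota_{2\pi}$.
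\end{enumerate}

For (M2), multiplication by $e^{i\theta}$ preserves $\beta$ and rotates $Y$ by $\theta$. Undoing this rotation in the end with a cutoff leaves $\tau_{\partial F}$ at $\theta = 2\pi$. In particular, transport along a path preserves fibered Dehn twists. For (M3), let $\psi_{\theta}$ be the transport. The isotopy $\psi_{\theta}^{-1}\iota_{\theta}$ is exact, so it equals $\eta_{\theta}\iota_{0}$ for a compactly supported Hamiltonian isotopy $\eta_{\theta}$. Take $\sigma = \psi_{2\pi}\eta_{2\pi}$.

We also need to follow compact pieces of level sets under perturbation.

\begin{lemma}\label{Lemma:Persistence}
Let $V \subset \C^{N}$ be a locally closed complex submanifold. Let $\Phi_{t}: V \to \C^{l}$ be holomorphic maps depending smoothly on $t$ in a finite dimensional vector space, and let $A \subset V$ be a compact set of regular points of $\Phi_{0}$. For small $t$ there is an embedding $\Psi$ of a neighborhood of $A$ into $V$ such that $\Phi_{t}\Psi = \Phi_{0}$ and $\Psi^{\ast}\beta - \beta$ is exact on each fiber of $\Phi_{0}$.
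\end{lemma}

\begin{proof}
Near $A \times [0,1]$ the map $(x,s) \mapsto (\Phi_{st}(x), s)$ is a submersion, and $d\beta$ is non-degenerate on its fibers. The $d\beta$-orthogonal lift of $\partial_{s}$ is $\partial_{s} + O(|t|)$. For small $t$, its flow from a neighborhood of $A \times \{0\}$ therefore exists up to time $1$. By Cartan's formula the flow changes $\beta$ on fibers by exact forms.
\end{proof}

\subsection{Surfaces in cones}\label{Sec:Cones}

Call a smooth surface $S$ \emph{extendable} if it is a transverse hyperplane section $X \cap \{x_{0} = 0\}$ of a smooth connected $3$-fold $X \subset \Proj^{N-1}$. Write $\widehat{S} \subset \widehat{X} \subset \C^{N}$ for the affine cones. Let $q$ be a homogeneous polynomial of degree $d$ cutting $S$ transversely in a curve $B$, and set
\begin{equation*}
F(S,d) = \widehat{S} \cap \{q = 1\}.
\end{equation*}
This is a $B$-surface and an unramified cyclic $d$-fold cover of $S \setminus B$. Up to a symplectomorphism preserving the fibered Dehn twist it does not depend on $q$. Indeed, the allowed $q$ form a connected set, and Gray's theorem applies equivariantly to the circle bundles $Y$. Note that $F(\Proj^{2}, d) = F_{d}$.

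More generally, take $\epsilon, c \in \C$ and a polynomial $Q$ with leading form $q$, and consider
\begin{equation}\label{Eq:Family}
W_{\epsilon} \cap \{Q = c\}, \quad \text{where } W_{\epsilon} = \widehat{X} \cap \{x_{0} = \epsilon\}.
\end{equation}
The closure of this surface meets the hyperplane at infinity transversely along $B$ and is smooth there. Hence singular points cannot escape to infinity as the parameters vary. The surfaces \eqref{Eq:Family} which avoid the origin and are transversely cut out form a connected family of $B$-surfaces containing $F(S,d)$.

For $\epsilon \neq 0$ we have $W_{\epsilon} \cong X \setminus S$. After adding a generic affine-linear function, $Q|_{W_{\epsilon}}$ has non-degenerate critical points with distinct values. Each contributes a $3$-cell to $W_{\epsilon}$, so their number is
\begin{equation}\label{Eq:Count}
n(X,d) = \chi(F(S,d)) - \chi(X \setminus S).
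\end{equation}

\begin{lemma}\label{Lemma:Root}
Fix $\epsilon$ and $Q$, and let $\mu$ be the monodromy of \eqref{Eq:Family} as $c$ traverses a large circle counterclockwise. Then $\mu$ is positive of length $n(X,d)$, and $\mu^{d}$ is the fibered Dehn twist.
\end{lemma}

\begin{proof}
For $R$ large, rescaling by $R^{-1/d}$ turns the surfaces with $c = Re^{i\theta}$ into small perturbations of $\widehat{S} \cap \{q = e^{i\theta}\}$. This holds uniformly when $\epsilon$ and the coefficients of $Q - q$ are bounded. So the loop is freely homotopic to $e^{i\theta/d}F(S,d)$, $\theta \in [0,2\pi]$, whatever $\epsilon$ and $Q$ are. The second claim now follows from (M2). The first follows from (M1) by taking $\epsilon \neq 0$ and $Q$ generic.
\end{proof}

\section{Long factorizations from commutator relations}\label{Sec:Commutators}

Here we define commutator relations and show how they lengthen factorizations of fibered Dehn twists.

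\subsection{Commutator relations}

\begin{defn}
An \emph{$(m,h)$-relation} on $F$ is an element of $G(F)$ which is both positive of length $m$ and a product of $h$ commutators.
\end{defn}

The entries of the commutators are arbitrary elements of $G(F)$. The product of an $(m,h)$-relation and an $(m',h')$-relation is an $(m+m',h+h')$-relation. We may always increase $h$ by appending trivial commutators.

Write $F \prec F'$ if every relatively compact open subset of $F$ embeds symplectically in $F'$. This is a transitive relation. An $(m,h)$-relation involves finitely many compactly supported maps and one compactly supported isotopy, so it holds in $G(U)$ for some relatively compact open $U \subset F$. Extending by the identity, we see that
\begin{equation}\label{Eq:Transfer}
\text{if } F \prec F' \text{ and } F \text{ has an } (m,h)\text{-relation, then so does } F'.
\end{equation}

The next lemma is a variant of the displacement argument used in \cite{BIP} to bound conjugation-invariant norms of commutators.

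\begin{lemma}\label{Lemma:Three}
Let $H$ be a subgroup of a group $G$ and let $r \in G$. Suppose that every element of $H$ commutes with $r^{3}$ and with every element of $rHr^{-1}$. Then for all $f, g \in H$ there are conjugates $r', r'', r'''$ of $r$ such that
\begin{equation*}
r^{3} = [g,f]\, r' r'' r'''.
\end{equation*}
\end{lemma}

\begin{proof}
The groups $H$, $rHr^{-1}$, $r^{2}Hr^{-2}$ commute with one another. For $a,b,c \in H$ write
\begin{equation*}
(a,b,c) = a \cdot rbr^{-1} \cdot r^{2}cr^{-2}.
\end{equation*}
Such triples multiply entrywise, and $r(a,b,c)r^{-1} = (c,a,b)$. Hence
\begin{equation*}
(a,b,c)\, r\, (a,b,c)^{-1} = (ac^{-1}, ba^{-1}, cb^{-1})\, r.
\end{equation*}
Apply this to $(f,1,1)$, $(1,1,g^{-1})$ and $(1,f,gf)$. It shows that $ur$, $vr$, $wr$ are conjugates of $r$, where
\begin{equation*}
u = (f, f^{-1}, 1), \quad v = (g, 1, g^{-1}), \quad w = (f^{-1}g^{-1}, f, g).
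\end{equation*}
Since $uvw = [f,g]$, we get $[f,g]r^{3} = (ur) \cdot r^{-1}(vr)r \cdot r^{-2}(wr)r^{2}$.
\end{proof}

\subsection{Cabling commutator relations}

As in the cabling of \cite[\S 4.2]{Avdek}, we pass to divisors of higher degree. The important feature of the next statement is that the bound on $d$ does not involve $m$.

\begin{thm}\label{Thm:Cabling}
Let $S \subset X$ be extendable, let $k$ be prime to $3$, and suppose that $F(S,k)$ has an $(m,h)$-relation with $h \geq 1$. Then for every $d \geq 3kh$, the fibered Dehn twist of $F(S,d)$ is positive of length
\begin{equation*}
d \cdot n(X,d) + m.
\end{equation*}
\end{thm}

\begin{proof}
Write $F(S,k) = \widehat{S} \cap \{p = 1\}$ with $p$ homogeneous of degree $k$. Choose $R$ large, so that the given relation $\prod_{i=1}^{h}[g_{i}, f_{i}]$ holds in $G(U)$ for $U = F(S,k) \cap \{|x| < R\}$. Put
\begin{equation*}
K = \widehat{S} \cap \{p^{3} = 1,\ |x| \leq R\}, \qquad A = \widehat{S} \cap \{|p| = 1,\ |x| \leq R\}.
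\end{equation*}
Then $K$ consists of three disjoint copies of $\overline{U}$, distinguished by the value of $p$. It is invariant under multiplication by $e^{2\pi i/(3k)}$. Since $3 \nmid k$, multiplication by $e^{2\pi i/3}$ permutes the three copies cyclically.

\emph{Step 1: Perturbing $p^{3}$.} The map $(x_{0}, p^{3}): \widehat{X} \setminus \{0\} \to \C^{2}$ is a submersion along $A$, by transversality of $S$ and Euler's identity for $p$. Perturb it to $(x_{0} - \epsilon, Q)$, where $\epsilon \neq 0$ is small and $Q - p^{3}$ is a small generic polynomial of degree $d \geq 3k$. By genericity:
\begin{itemize}
\item the leading form of $Q$ cuts $S$ transversely;
\item $Q|_{W_{\epsilon}}$ has $n = n(X,d)$ non-degenerate critical points with distinct values;
\item no critical value lies on the unit circle.
\end{itemize}
By \S \ref{Sec:Cones} it suffices to prove the theorem for $F = W_{\epsilon} \cap \{Q = 1\}$.

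Let $\sigma \in G(F)$ be the monodromy of $Q|_{W_{\epsilon}}$ around the unit circle, and let $n_{1}$ be the number of critical values inside that circle. By (M1), the monodromy around a large circle is
\begin{equation*}
\mu = \sigma\nu,
\end{equation*}
with $\sigma$ positive of length $n_{1}$ and $\nu$ positive of length $n - n_{1}$.

\emph{Step 2: The action of $\sigma$ on $K$.} Let $\Psi$ be given by Lemma \ref{Lemma:Persistence} for this perturbation and the set $A$. The embeddings
\begin{equation*}
\iota_{\theta}: K \to W_{\epsilon} \cap \{Q = e^{i\theta}\}, \qquad \iota_{\theta}(x) = \Psi(e^{i\theta/(3k)}x)
\end{equation*}
satisfy the hypothesis of (M3). So $\sigma$ has a representative which preserves $\iota_{0}(K)$ and acts on it as multiplication by $e^{2\pi i/(3k)}$.

Put $r = \sigma^{k}$, which acts on $\iota_{0}(K)$ as $e^{2\pi i/3}$. Then $r$ moves $\iota_{0}(U)$ off itself, and $r^{3}$ fixes $\iota_{0}(U)$ pointwise. Therefore Lemma \ref{Lemma:Three} applies to $r$ and the image $H$ of $G(U)$ in $G(F)$.

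\emph{Step 3: Counting.} Apply Lemma \ref{Lemma:Three} to each of the $h$ pairs $f_{i}, g_{i}$ and multiply the resulting identities. Moving the commutators to the left only conjugates the other factors, so
\begin{equation*}
\sigma^{3kh} = r^{3h} = \prod_{i=1}^{h}[g_{i}, f_{i}] \cdot (\text{a product of } 3h \text{ conjugates of } r).
\end{equation*}
Thus $\sigma^{3kh}$ is positive of length $m + 3khn_{1}$. In the same way, $\mu^{3kh} = (\sigma\nu)^{3kh}$ equals $\sigma^{3kh}$ times a product of $3kh$ conjugates of $\nu$. So $\mu^{3kh}$ is positive of length $m + 3khn$. By Lemma \ref{Lemma:Root},
\begin{equation}\label{Eq:Final}
\tau_{\partial F} = \mu^{3kh}\mu^{d - 3kh}
\end{equation}
is positive of length $m + dn$.
\end{proof}

\section{Embeddings into high-degree Fermat surfaces}\label{Sec:Embedding}

Our commutator relations will be found on surfaces of higher codimension. In this section we show how to move them into Fermat surfaces.

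\subsection{Lefschetz fibrations and winding numbers}

Let $\Sigma$ be a compact, connected, oriented real surface with boundary. Let $\vec{v} = (v_{1}, \dots, v_{l})$ be a tuple of homologically non-trivial simple closed curves on it. Write $W(\Sigma; \vec{v})$ for the completed Weinstein total space of the Lefschetz fibration with these vanishing cycles. We use the following facts.

\begin{enumerate}
\item[(L1)] Up to symplectomorphism, $W(\Sigma; \vec{v})$ is unchanged by isotopies and Hurwitz moves of $\vec{v}$. Every connected, complete, finite type Weinstein $4$-manifold has this form \cite{GP, CE}.
\item[(L2)] Attaching $1$-handles to $\Sigma$, or inserting curves into $\vec{v}$, attaches Weinstein handles to the total space. So the old total space is $\prec$ the new one.
\item[(L3)] Let $\Sigma_{e}$ be the Milnor fiber of $x^{e} + y^{e}$ and let $\vec{u}$ be a distinguished basis of vanishing cycles. Projection to $z$, after Morsifying $x^{e} + y^{e}$, identifies $\{x^{e} + y^{e} + z^{n} = 1\}$ with $W(\Sigma_{e}; \vec{u}^{\,n})$, where $\vec{u}$ is repeated $n$ times; see \cite[\S 2]{Keating:Tori}. The product of the twists along $\vec{u}^{\,e}$ is the boundary multitwist, which is central \cite{AA}.
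\end{enumerate}

A framing of $\Sigma$ gives each oriented simple closed curve $a$ a winding number $w(a)$. With a suitable sign convention for intersection numbers,
\begin{equation}\label{Eq:Winding}
w(\tau_{b}a) = w(a) + (a \cdot b)\, w(b).
\end{equation}
Also, the winding numbers of the oriented boundary curves of a pair of pants sum to $\pm 1$. See \cite{HJ} for both facts. The surface $\Sigma_{e}$ has genus $(e-1)(e-2)/2$ and is framed by the Hamiltonian vector field of $x^{e} + y^{e}$. We need the following case of a theorem of Portilla Cuadrado and Salter.

\begin{thm}[{\cite[Theorem B]{PS}}]\label{Thm:PS}
For $e \geq 5$, every non-separating simple closed curve in $\Sigma_{e}$ of winding number zero is a vanishing cycle. That is, it lies in the orbit of $u_{1}$ under the group $\Gamma$ generated by the twists along the entries of $\vec{u}$.
\end{thm}

\subsection{The embedding theorem}

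\begin{thm}\label{Thm:Embedding}
Let $F$ be a connected, complete, finite type Weinstein $4$-manifold with $c_{1}(F) = 0 \in H^{2}(F;\Z)$. Then $F \prec F_{d}$ for all large $d$.
\end{thm}

\begin{proof}
Write $F = W(\Sigma; \vec{v})$. After a stabilization we may assume $l \geq 1$. For any framing of $\Sigma$, the class $c_{1}(F)$ is represented by the cocycle with value $w(v_{i})$ on the $i$th $2$-handle \cite{Gompf}. Since $c_{1}(F) = 0$, these values are the pairings of the $v_{i}$ with a class in $H^{1}(\Sigma;\Z)$. Changing the framing by that class, we arrange that $w(v_{i}) = 0$ for all $i$.

\emph{Step 1: A framed embedding $\Sigma \subset \Sigma_{e}$.} Take $e$ large, and let $c \subset \Sigma_{e}$ be a non-separating vanishing cycle, so $w(c) = 0$. Choose an orientation-preserving embedding of $\Sigma$ into the interior of $\Sigma_{e} \setminus c$ such that $\Sigma_{e} \setminus (\Sigma \cup c)$ is connected. We will correct the framing which it induces on $\Sigma$.

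Present $\Sigma$ as a disk with bands, and let $a_{i}$ be a simple closed curve running once over the $i$th band and over no other. A framing of $\Sigma$ is determined up to homotopy by the numbers $w(a_{i})$. The cocore of the $j$th band closes up in the connected complement to a simple closed curve $\gamma_{j}$, disjoint from $c$, with $a_{i} \cdot \gamma_{j} = \delta_{ij}$.

Let $\gamma_{j}'$ be a band sum of $\gamma_{j}$ with $c$, pushed off so that $\gamma_{j}, \gamma_{j}', c$ bound a pair of pants. Orient it so that $[\gamma_{j}'] = [\gamma_{j}] \pm [c]$. Then $w(\gamma_{j}') - w(\gamma_{j}) = \pm 1$. The map $P_{j} = \tau_{\gamma_{j}'}\tau_{\gamma_{j}}^{-1}$ is supported away from $c$. By \eqref{Eq:Winding}, every curve $a$ disjoint from $c$ satisfies
\begin{equation*}
w(P_{j}a) = w(a) \pm a \cdot \gamma_{j}, \qquad [P_{j}a] \in [a] + \Z[c],
\end{equation*}
with a sign depending only on $j$. The second formula shows that $P_{j}$ preserves all the numbers $a \cdot \gamma_{i}$. So by composing the embedding with suitable powers of the $P_{j}$, we can give the $w(a_{i})$ any prescribed values.

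We may therefore assume that the embedding preserves framings. Its complement is still connected, so $\Sigma_{e}$ is obtained from $\Sigma$ by attaching $1$-handles. Each $v_{i}$ pairs non-trivially with some $\gamma_{j}$ and so is non-separating in $\Sigma_{e}$. By Theorem \ref{Thm:PS}, $v_{i} = \phi_{i}(u_{1})$ for some $\phi_{i} \in \Gamma$.

\emph{Step 2: Hurwitz moves.} Consider a tuple whose product of twists is central. It is Hurwitz equivalent to its image under any element of the group generated by those twists \cite{Auroux}. To see this, note that centrality makes cyclic permutation a Hurwitz equivalence. Now move a chosen entry past all the others, applying its twist to them, and return it to its place by a cyclic permutation.

By (L3), $\vec{u}^{\,e}$ is thus Hurwitz equivalent to $\phi_{i}(\vec{u}^{\,e})$, which begins with $v_{i}$. So $\vec{u}^{\,el}$ is Hurwitz equivalent to a tuple containing $\vec{v}$ as an ordered subtuple. By (L1)--(L3),
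\begin{equation*}
F \prec \{x^{e} + y^{e} + z^{el} = 1\}.
\end{equation*}

\emph{Step 3: Raising the degree.} Let $d > el$. By Lemma \ref{Lemma:Persistence}, any relatively compact open subset of the last surface embeds symplectically in
\begin{equation*}
\{x^{e} + y^{e} + z^{el} + t_{1}(x^{d} + y^{d} + z^{d}) + t_{2} = 1\}
\end{equation*}
for small $t_{1}, t_{2}$. For $t_{1} \neq 0$ and generic $t_{2}$ this is a smooth member of the family \eqref{Eq:Family} for $S = \Proj^{2}$. It is therefore symplectomorphic to $F_{d}$.
\end{proof}

\section{Del Pezzo examples}\label{Sec:DelPezzo}

Let $S_{7} \subset \Proj^{7}$ and $S_{6} \subset \Proj^{6}$ be the anticanonically embedded del Pezzo surfaces of degrees $7$ and $6$. Each is unique up to projective equivalence. Their Euler characteristics are $5$ and $6$, and both are extendable:
\begin{enumerate}
\item $S_{7}$ is a hyperplane section of the blow-up $V_{7} \subset \Proj^{8}$ of $\Proj^{3}$ at a point, embedded by the quadrics through that point. Here $\chi(V_{7}) = 6$.
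\item $S_{6}$ is a hyperplane section both of $X^{+} = (\Proj^{1})^{3} \subset \Proj^{7}$ and of the flag variety $X^{-} \subset \Proj^{7}$, a $(1,1)$ divisor in $\Proj^{2} \times \Proj^{2}$. Here $\chi(X^{+}) = 8$ and $\chi(X^{-}) = 6$.
\end{enumerate}
For both surfaces $K_{S} = \bigO(-1)$. Its pullback under the covering $F(S,k) \to S \setminus B$ has a tautological nowhere vanishing section. Hence $c_{1}(F(S,k)) = 0$ for all $k$.

\subsection{Degree $7$: long words which are commutators}

We move a blown-up point around an elliptic curve. Families of this kind are classical in the deformation theory of simple elliptic singularities \cite{Merindol}. Compactly supported symplectomorphisms of these del Pezzo complements, including ones arising from monodromy, are studied by Hacking and Keating \cite{HK}.

\begin{thm}\label{Thm:Heisenberg}
Let $M = F(S_{7}, 1)$. There are $f, g \in G(M)$ such that $[f, g^{j}] = \tau_{\partial M}^{56j}$ for all $j$. In particular $M$ has a $(224j, 1)$-relation for every $j \geq 0$.
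\end{thm}

\begin{proof}
Let $E \subset \Proj^{1} \times \Proj^{1}$ be a smooth curve of bidegree $(2,2)$. It has genus $1$ and its normal bundle has degree $8$. We can therefore choose an origin $o \in E$ for which that bundle is $\bigO(8o)$.

Let $\mathcal{Z}$ be the blow-up of $(\Proj^{1} \times \Proj^{1}) \times E$ along the curve $\{(7t, t) : t \in E\}$, where $7t$ is computed in the group $E$. Let $\mathcal{B} \subset \mathcal{Z}$ be the proper transform of $E \times E$. Each fiber $Z_{t}$ of $\mathcal{Z} \to E$ is a del Pezzo surface of degree $7$, and $B_{t} = \mathcal{B} \cap Z_{t}$ is a smooth anticanonical curve.

Parametrize $\mathcal{B}$ by $(x,t) \mapsto (x - t, t)$. The center of the blow-up is then $\{x = 8t\}$, so the normal bundle of $\mathcal{B}$ is
\begin{equation*}
\mathcal{N} = a^{\ast}\bigO(8o) \otimes b^{\ast}\bigO(-o), \qquad a(x,t) = x - t, \quad b(x,t) = x - 8t.
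\end{equation*}
On $E \times \{t\}$ this is the bundle of the divisor $8[t] - [8t]$, which is $\bigO(7o)$ by Abel's theorem. By the seesaw principle, $\mathcal{N} \cong \bigO(7o) \boxtimes \mathcal{A}$ for a line bundle $\mathcal{A} \to E$. Restricting to $\{o\} \times E$ gives
\begin{equation*}
\deg \mathcal{A} = 8 - 8^{2} = -56.
\end{equation*}

Let $P$ be the complement of the zero section in $\mathcal{A}$. Fix a basis $e_{1}, \dots, e_{7}$ of $H^{0}(E, \bigO(7o))$, embedding $E$ as a curve $B \subset \Proj^{6}$. We construct a family of $B$-surfaces over $P$. As $H^{1}(Z_{t}, \bigO) = 0$, restriction to $B_{t}$ defines a surjection of vector bundles over $E$,
\begin{equation*}
H^{0}(Z_{t}, \bigO(B_{t})) \to H^{0}(E, \bigO(7o)) \otimes \mathcal{A}_{t}.
\end{equation*}
Its kernel is spanned by the section $y$ defining $\mathcal{B}$. Choose a smooth, fiberwise complex-linear right inverse. For $(t, \xi) \in P$ let $s_{i}$ be the image of $e_{i} \otimes \xi$ under this inverse.

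Then $[s_{1} : \dots : s_{7} : y]$ is an anticanonical embedding of $Z_{t}$, whose section by the hyperplane $y = 0$ is the fixed curve $B$. The affine parts $M_{t,\xi} \subset \C^{7}$ form a family of $B$-surfaces, each a copy of $M$, and
\begin{equation*}
M_{t, e^{i\theta}\xi} = e^{i\theta}M_{t,\xi}.
\end{equation*}
By (M2), the fiber circle $\zeta \in \pi_{1}(P)$ has monodromy $\tau_{\partial M}$.

The space $P$ retracts onto a circle bundle of Euler number $-56$ over a torus. So $\zeta$ is central in $\pi_{1}(P)$, and $\zeta^{56} = [\alpha, \gamma]$ for lifts $\alpha, \gamma$ of a suitably ordered basis of $\pi_{1}(E)$. Centrality gives $\zeta^{56j} = [\alpha, \gamma^{j}]$. Take $f$ and $g$ to be the monodromies of $\alpha$ and $\gamma$.

Finally $\chi(M) = 5$, so $n(V_{7}, 1) = 4$. By Lemma \ref{Lemma:Root}, $\tau_{\partial M}$ is positive of length $4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:Explicit}]
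Here $F = F(S_{7}, 3)$. By adjunction a smooth curve in $|-3K_{S_{7}}|$ has Euler characteristic $-42$. Therefore $\chi(F) = 3(5 + 42) = 141$ and $n(V_{7}, 3) = 140$. Apply Theorem \ref{Thm:Cabling} with $k = h = 1$, $d = 3$ and $m = 224j$.
\end{proof}

\subsection{Degree $6$: a relation of length two}

To fill the gaps between multiples of $224$ we use the pair $X^{\pm}$. It underlies Oba's relation \cite{Oba:Relation} and the cables of that relation in \cite[\S 5.3]{Avdek}. What we need in addition is that all the twists in the relation are conjugate.

\begin{lemma}\label{Lemma:Two}
The surface $M' = F(S_{6}, 2)$ has a $(2, h_{0})$-relation for some $h_{0}$.
\end{lemma}

\begin{proof}
Choose coordinates in which $X^{+}$ and $X^{-}$ have the same section $S = S_{6}$ by $\{x_{0} = 0\}$. The two families \eqref{Eq:Family} then coincide along $\epsilon = 0$. We have $\chi(M') = 2(6 + 12) = 36$. So by Lemma \ref{Lemma:Root}, one and the same $\mu \in G(M')$ has factorizations of lengths
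\begin{equation*}
n(X^{+}, 2) = 34, \qquad n(X^{-}, 2) = 36.
\end{equation*}
We claim that all twists in both factorizations are conjugate in $G(M')$. Given this, their common class $t$ in the abelianization satisfies $34t = 36t$. The square of any one of the twists then lies in the commutator subgroup, which proves the lemma.

Fix $a \in \widehat{S} \setminus \{0\}$ and put $Q(x) = q(x - a)$ for a generic quadratic form $q$. Then $q$ cuts $S$ transversely, $Q(0) \neq 0$, and $a$ is a non-degenerate critical point of $Q|_{\widehat{S}}$. By Bertini's theorem, $a$ is the only singular point of $\widehat{S} \cap \{Q = 0\}$. We compute the two factorizations using $Q + \ell$ on $W_{\epsilon}^{\pm}$, with $\epsilon \neq 0$ small and $\ell$ a small generic affine-linear function.

First we show that the two factorizations share a conjugacy class of twists. Fix a small $\delta > 0$. For all sufficiently small $\epsilon$ and $\ell$, the function $Q + \ell$ on $W_{\epsilon}^{\pm}$ has exactly one critical point over the disk $|c| \leq \delta$. It is the non-degenerate point near $a$. So the monodromy around $|c| = \delta$ at $\epsilon = 0$, $\ell = 0$ is conjugate to a twist in each factorization.

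Next we show that the twists within one factorization are conjugate. Fix $W = W_{\epsilon}^{\pm}$ and consider
\begin{equation*}
I = \{(x, \ell) : x \in W,\ \ell \text{ affine-linear},\ (Q + \ell)(x) = 0,\ d(Q + \ell)|_{T_{x}W} = 0\}.
\end{equation*}
This is an affine space bundle over $W$, hence irreducible. Its projection to the space of all $\ell$ is proper, since singular points cannot escape to infinity. Let $I^{\circ} \subset I$ be the subset where $x$ is non-degenerate and is the only singular point of $W \cap \{Q + \ell = 0\}$. By properness $I^{\circ}$ is Zariski open, and so it is path connected.

Each twist in the factorization is the monodromy of a small loop $\{Q + \ell = \rho e^{i\theta}\}$ associated to a point of $I^{\circ}$. Paths in $I^{\circ}$ give free homotopies between these loops. This proves the claim.
\end{proof}

\subsection{Fermat surfaces}

\begin{proof}[Proof of Theorem \ref{Thm:Main}]
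The Weinstein manifolds $M$ and $M'$ are connected and have $c_{1} = 0$. By Theorem \ref{Thm:Embedding} there is a $k$ prime to $3$ with $M \prec F_{k}$ and $M' \prec F_{k}$. By \eqref{Eq:Transfer}, Theorem \ref{Thm:Heisenberg} and Lemma \ref{Lemma:Two}, $F_{k}$ has a $(2, h_{0})$-relation and has $(224j, 1)$-relations for all $j \geq 0$.

Every even $m' \geq 0$ can be written as $224j + 2i$ with $j \geq 0$ and $0 \leq i \leq 111$. So $F_{k}$ has an $(m', h)$-relation, where
\begin{equation*}
h = 1 + 111h_{0}
\end{equation*}
does not depend on $m'$.

Set $d_{0} = 3kh + 1$ and apply Theorem \ref{Thm:Cabling} to $\Proj^{2} \subset \Proj^{3}$. Since $\chi(F_{d}) = 1 + (d-1)^{3}$, we have $n(\Proj^{3}, d) = (d-1)^{3}$. Thus for every $d \geq d_{0}$ and every even $m' \geq 0$, the class $\tau_{\partial F_{d}}$ is positive of length $d(d-1)^{3} + m'$. The number $d(d-1)^{3}$ is even, and odd lengths are excluded by Lemma \ref{Lemma:Parity}.
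\end{proof}

\subsection{Fillings and closed $6$-manifolds}

Let $Z$ be the closure of a $B$-surface $F$. By \cite{CDvK}, the open book with page $F$ and monodromy $\tau_{\partial F}$ is the Boothby--Wang bundle over $(Z, \bigO(1))$. A positive factorization of length $m$ gives a Weinstein filling of this bundle. The filling is obtained from the product of $F$ with a disk by attaching $m$ handles of index $3$.

\begin{proof}[Proof of Corollary \ref{Cor:Fillings}]
(1) For $F = F_{d}$ the Boothby--Wang bundle is the stated link. Use the factorization of length $d(d-1)^{3} + 2j$ constructed above. As $d > 3kh$, the factorization \eqref{Eq:Final} ends with an unmodified copy of the factorization of $\mu$. The corresponding $(d-1)^{3}$ handles produce $W_{\epsilon} \cong \C^{3}$, which is contractible. The other $(d-1)^{4} + 2j$ handles then give a wedge of that many $3$-spheres, up to homotopy.

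(2) Take $F$ from Theorem \ref{Thm:Explicit}. Its closure $Z$ is the cyclic triple cover of $S_{7}$ branched along $B$. So $K_{Z} = \bigO(1)$, $K_{Z}^{2} = 21$ and $\chi(Z) = 99$. Taking $\epsilon \neq 0$ in \eqref{Eq:Family} shows that $Z$ is diffeomorphic to a cubic section of $V_{7}$. It is therefore simply connected, and $b_{2}(Z) = 97$.

Take the filling given by the factorization of length $420 + 224j$, and collapse the circle fibers of its boundary by a symplectic cut. The result is a closed symplectic manifold $X_{j}$ containing $Z$ with normal bundle $\bigO(1)$. After rescaling, $[\omega]$ is Poincar\'{e} dual to $Z$. Hence $\int \omega^{3} = 21$ and
\begin{equation*}
\chi(X_{j}) = 141 - (420 + 224j) + 99 = -180 - 224j.
\end{equation*}
The manifold $X_{j}$ is obtained from a neighborhood of $Z$ by attaching handles of index at least $3$. So $X_{j}$ is simply connected and $H^{2}(X_{j};\Z) \to H^{2}(Z;\Z)$ is injective, which gives $b_{2}(X_{j}) \leq 97$. Finally $c_{1}(X_{j})|_{Z} = c_{1}(Z) + c_{1}(\bigO(1)) = 0$, so $c_{1}(X_{j}) = 0$.
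\end{proof}

\begin{thebibliography}{99}

\bibitem{AA} B. Acu and R. Avdek, \emph{Symplectic mapping class group relations generalizing the chain relation}, Internat. J. Math. 27 (2016).

\bibitem{Auroux} D. Auroux, \emph{A stable classification of Lefschetz fibrations}, Geom. Topol. 9 (2005).

\bibitem{Avdek} R. Avdek, \emph{Symplectic mapping class relations from pencil pairs}, arXiv:2404.08484.

\bibitem{BKM} R. \.{I}. Baykur, M. Korkmaz and N. Monden, \emph{Sections of surface bundles and Lefschetz fibrations}, Trans. Amer. Math. Soc. 365 (2013).

\bibitem{BMV} R. \.{I}. Baykur, N. Monden and J. Van Horn-Morris, \emph{Positive factorizations of mapping classes}, Algebr. Geom. Topol. 17 (2017).

\bibitem{BV1} R. \.{I}. Baykur and J. Van Horn-Morris, \emph{Families of contact $3$-manifolds with arbitrarily large Stein fillings}, J. Differential Geom. 101 (2015).

\bibitem{BV2} R. \.{I}. Baykur and J. Van Horn-Morris, \emph{Topological complexity of symplectic $4$-manifolds and Stein fillings}, J. Symplectic Geom. 14 (2016).

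\bibitem{BIP} D. Burago, S. Ivanov and L. Polterovich, \emph{Conjugation-invariant norms on groups of geometric origin}, Adv. Stud. Pure Math. 52 (2008).

\bibitem{CDvK} R. Chiang, F. Ding and O. van Koert, \emph{Open books for Boothby--Wang bundles, fibered Dehn twists and the mean Euler characteristic}, J. Symplectic Geom. 12 (2014).

\bibitem{CE} K. Cieliebak and Y. Eliashberg, \emph{From Stein to Weinstein and back}, Amer. Math. Soc. Colloq. Publ. 59 (2012).

\bibitem{DKP} E. Dalyan, M. Korkmaz and M. Pamuk, \emph{Arbitrarily long factorizations in mapping class groups}, Int. Math. Res. Not. (2015).

\bibitem{GP} E. Giroux and J. Pardon, \emph{Existence of Lefschetz fibrations on Stein and Weinstein domains}, Geom. Topol. 21 (2017).

\bibitem{Gompf} R. Gompf, \emph{Handlebody construction of Stein surfaces}, Ann. of Math. 148 (1998).

\bibitem{HK} P. Hacking and A. Keating, \emph{Symplectomorphisms of some Weinstein $4$-manifolds}, arXiv:2112.06797.

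\bibitem{HJ} S. Humphries and D. Johnson, \emph{A generalization of winding number functions on surfaces}, Proc. London Math. Soc. 58 (1989).

\bibitem{Keating:Free} A. Keating, \emph{Dehn twists and free subgroups of symplectic mapping class groups}, J. Topol. 7 (2014).

\bibitem{Keating:Tori} A. Keating, \emph{Lagrangian tori in four-dimensional Milnor fibres}, Geom. Funct. Anal. 25 (2015).

\bibitem{Lazarev} O. Lazarev, \emph{Maximal contact and symplectic structures}, J. Topol. 13 (2020).

\bibitem{Merindol} J.-Y. M\'{e}rindol, \emph{Les singularit\'{e}s simples elliptiques, leurs d\'{e}formations, les surfaces de del Pezzo et les transformations quadratiques}, Ann. Sci. \'{E}cole Norm. Sup. 15 (1982).

\bibitem{Oba:Fillings} T. Oba, \emph{Higher-dimensional contact manifolds with infinitely many Stein fillings}, Trans. Amer. Math. Soc. 370 (2018).

\bibitem{Oba:Relation} T. Oba, \emph{A four-dimensional mapping class group relation}, arXiv:2106.10914.

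\bibitem{PS} P. Portilla Cuadrado and N. Salter, \emph{Vanishing cycles, plane curve singularities, and framed mapping class groups}, Geom. Topol. 25 (2021).

\bibitem{Seidel:Graded} P. Seidel, \emph{Graded Lagrangian submanifolds}, Bull. Soc. Math. France 128 (2000).

\bibitem{Seidel:LES} P. Seidel, \emph{A long exact sequence for symplectic Floer cohomology}, Topology 42 (2003).

\bibitem{Zhou} Z. Zhou, \emph{A note on contact manifolds with infinite fillings}, arXiv preprint (2023).

\end{thebibliography}

\end{document}
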